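\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\rm\theenumi)}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\gA}{\mathfrak A}
\newcommand{\pp}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\DeclareMathOperator{\her}{her}
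\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}

\title{The nuclear dimension of $C^*$-algebras\\ graded by a semilattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The subject of this paper is the nuclear dimension of $C^*$-algebras graded by a semilattice.

\medskip
These algebras come from the work of A.~Boutet de Monvel and V.~Georgescu on $N$-body Hamiltonians (see \cite{abg}). A grading of $\gA$ by a semilattice $\cL$ is a linearly independent family $(A_i)_{i\in\cL}$ of $C^*$-subalgebras, called the components, whose sum is dense and which satisfy $A_iA_j\subset A_{i\wedge j}$. The general theory was developed by A.~Mageira \cite{mag}. She proved that $\gA$ can be rebuilt from its components and their products \cite[Th\'eor\`eme 3.1.2]{mag}, and that $\gA$ is nuclear exactly when all its components are \cite[Proposition 5.2.1]{mag}.

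The nuclear dimension of W.~Winter and J.~Zacharias \cite{wz} is a quantitative form of nuclearity, so one would like to read it from the components too. For an ideal $J$ of $A$, they proved
\[
\max(\dn J,\dn A/J)\le \dn A\le \dn J+\dn A/J+1. \tag{$*$}
\]
Iterating $(*)$ gives a bound for $\dn\gA$ which grows with the length of the chains of $\cL$. It gives nothing when these lengths are unbounded.

Whether the first inequality of $(*)$ is always an equality is an open problem, see \cite[Question A]{ensw} and \cite[Problem LXXXII]{stw}. Equality holds for quasidiagonal extensions \cite{rst}. L.~Brake and W.~Winter \cite{bw} proved it for the Toeplitz algebra, and their method was extended to other classes of ideals and quotients in \cite{ev}, \cite{gt} and \cite{ensw}. The closest recent work is that of S.~Evington, G.~Faurot and C.~Schafhauser \cite{efs}, who estimate the dimension of full extensions with stable ideal by means of a ``faithful'' variant of nuclear dimension, and who study graph algebras. In another direction, the preprint \cite{oa} bounds by one the dimension of every separable nuclear $\mathcal Z$-stable algebra. We use neither of these last two works. To our knowledge, $(*)$ is the only estimate in the literature which applies to every extension.

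\medskip
Our results are the following.

\begin{thmA}
For every semilattice $\cL$ and every graded $C^*$-algebra $(\gA,(A_i)_{i\in\cL})$,
\[
\sup_{i\in\cL}\dn A_i\ \le\ \dn\gA\ \le\ 1+\sup_{i\in\cL}\dn A_i .
\]
\end{thmA}

In particular, $\gA$ has finite nuclear dimension if and only if the dimensions of its components are bounded. Theorem A follows from a statement about extensions which need not split.

\begin{thmB}
Let $0=J_0\subset J_1\subset\dots\subset J_N=A$ be closed ideals of a $C^*$-algebra $A$. Then
\[
\dn A\le 1+\max_{1\le l\le N}\dn (J_l/J_{l-1}).
\]
In particular, $\dn A\le1+\max(\dn J,\dn A/J)$ for every closed ideal $J$.
\end{thmB}

Thus the sum in $(*)$ can be replaced by a maximum, and the extra unit is paid only once, however many extensions are made. We do not know whether this unit can be removed. The problem quoted above is therefore answered up to an error of one, and is not settled.

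\medskip
The proof has three ingredients.
\begin{itemize}
\item A colour of the quotient is merged with the same colour of a much finer approximation of the ideal, as in the union theorem for asymptotic dimension \cite{bd}. The cut that this requires is given by Lin's theorem, whose use for extensions goes back to \cite{bw}.
\item The merging works where the downward map of the quotient is almost a multiple of a homomorphism. We arrange this by removing thin slices. Each slice is hidden in a cone over $\cO_2$, placed in matrix algebras by Voiculescu's theorem; this use of quasidiagonality follows A.~Tikuisis and W.~Winter \cite{tiw}. A general position argument makes the slices of different colours orthogonal.
\item Everything removed, in all the extensions together, fits into one more colour. This comes from $\cO_2$-stable uniqueness for elements with full spectrum, in the spirit of \cite{bgsw}.
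\end{itemize}

The paper is divided as follows.
\begin{itemize}
\item Section 1 collects the results that we quote.
\item Section 2 describes coloured approximations inside ultrapowers.
\item Sections 3 and 4 contain the general position argument and the slicing.
\item Section 5 proves Theorem B, and Section 6 proves Theorem A.
\item Section 7 gives examples.
\end{itemize}

\section{Preliminaries and reminders}

We write $\K$ for the compact operators, with matrix units $e_{\nu\mu}$ ($\nu,\mu\ge0$), and $A^+$ for $A$ with a unit adjoined. The hereditary subalgebra generated by $S$ is $\her(S)$. For $\eta>0$, let $f_\eta$ be the continuous function on $[0,\infty)$ which is $0$ on $[0,\eta/2]$, is $1$ on $[\eta,\infty)$, and is affine in between. We fix a positive element $\kappa\in\cO_2$ with spectrum $[0,1]$.

\subsection{Nuclear dimension}

\paragraph{Order zero maps.} An \emph{order zero map} is a completely positive map which preserves orthogonality. It is not assumed contractive unless we say so. The following facts come from \cite{wz0}. An order zero map $\varphi:A\to B$ has the form $s\Pi(\cdot)$, where $\Pi:A\to B^{**}$ is a homomorphism commuting with the positive element $s$ and having the same support. We call $\Pi$ the \emph{support homomorphism}. If $A$ is unital, then $s=\varphi(1)$, and whatever commutes with $\varphi(A)$ commutes with $\Pi(A)$. For $f\ge0$ continuous with $f(0)=0$, the map $f(\varphi)=f(s)\Pi$ has order zero and takes values in $C^*(\varphi(A))$. Contractive order zero maps on $A$ correspond to homomorphisms on the cone $C_0(0,1]\otimes A$.

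Cones over finite-dimensional algebras are projective \cite{lo}. Hence order zero maps with finite-dimensional domain lift along quotient maps, with the same norm.

\paragraph{Nuclear dimension.} We have $\dn A\le n$ if the identity of $A$ is a point-norm limit of maps $\sum_{j=0}^n\varphi_j\rho_j$, where $\rho_j:A\to F_j$ is a completely positive contraction into a finite-dimensional algebra and $\varphi_j:F_j\to A$ is a contractive order zero map. The indices $j$ are the \emph{colours}.

\begin{proposition}[{\cite[Section 2 and Proposition 3.2]{wz}}]\label{perm}\
\begin{enumerate}
\item Nuclear dimension does not increase on passing to quotients or hereditary subalgebras. It is unchanged by adjoining a unit and by tensoring with $M_m$ or $\K$. The condition $\dn\le n$ passes to inductive limits.
\item Finite nuclear dimension is preserved by tensor products and extensions.
\item If $\dn A\le n$, every countable subset of $A$ lies in a separable subalgebra of nuclear dimension at most $n$.
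\item If $A$ is unital, the approximations can be chosen with $\rho_j(a)\rho_j(b)-\rho_j(1)\rho_j(ab)\to0$ for all $a,b\in A$.\qed
\end{enumerate}
\end{proposition}

\subsection{Four theorems}

\begin{theorem}[Lin \cite{lin}]\label{lin}
For every $\eps>0$ there is $\delta>0$ such that two self-adjoint contractions in a matrix algebra of any size, whose commutator has norm less than $\delta$, are within $\eps$ of two commuting self-adjoint matrices.\qed
\end{theorem}

\begin{theorem}[Voiculescu \cite{vo}]\label{qd}
The cone over a separable $C^*$-algebra has an asymptotically multiplicative and asymptotically isometric sequence of completely positive contractions into matrix algebras.\qed
\end{theorem}

An algebra $E$ is \emph{$\cO_2$-stable} if $E\cong E\otimes\cO_2$.

\begin{theorem}[{Toms and Winter \cite[Corollary 3.3 and Theorem 4.3]{tow}}]\label{ssa}
Quotients and extensions of separable $\cO_2$-stable algebras are $\cO_2$-stable.\qed
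\end{theorem}

\begin{theorem}[{Gabe \cite[Theorem 3.23 and Proposition 3.10]{ga}}]\label{gabe}
Let $E$ be separable and $\cO_2$-stable, and let $\alpha,\beta$ be homomorphisms from a separable nuclear algebra into $E$. Suppose that $\alpha(x)$ and $\beta(x)$ generate the same closed ideal for every $x$. Then $\alpha\oplus0$ and $\beta\oplus0$ are approximately unitarily equivalent in $M_2(E^+)$.\qed
\end{theorem}

We apply this only to the functional calculi of two positive elements of $E$. The hypothesis then holds if the two elements have the same nonzero spectrum in every irreducible representation.

\subsection{Ultraproducts}

All ultrafilters are free and live on countable sets. We use Kirchberg's \emph{$\eps$-test} \cite[Appendix A]{ki} in the following form. Consider countably many $*$-polynomial equations in countably many bounded unknowns, with coefficients in an ultraproduct. If any finitely many of them can be solved with arbitrary precision, then all of them can be solved exactly and simultaneously.

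A \emph{matricial algebra} is an ultraproduct $F=\prod_\omega F_k$ of finite-dimensional algebras. An order zero map $F\to A_\omega$ is \emph{internal} if it is induced by a bounded sequence of order zero maps $F_k\to A$. Internal maps are stable under functional calculus and under conjugation by unitaries.

\begin{remark}\label{iter}
If $B_1$ is an ultrapower of $A$, so is $(B_1)_\omega$, for the product ultrafilter. The ultrapower of an internal map is again internal. Moreover, a bounded sequence of order zero maps $F_k\to B_1$, with $F_k$ finite-dimensional, induces an internal map $\prod_\omega F_k\to(B_1)_\omega$. Indeed each of these maps lifts, and $F_k$ is its own ultrapower.
\end{remark}

\section{Charts}

In this section $B=A_\omega$, with $A$ unital.

\begin{definition}
Let $C\subset B$ be a unital subalgebra. A \emph{chart} for $C$ is a triple $(F,\varphi,\rho)$, where $F$ is matricial, $\varphi:F\to B$ is an internal order zero map, $\rho:C\to F$ is an order zero map, and
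\[
\varphi(\rho(c))=c\,\varphi(\rho(1))\qquad(c\in C).
\]
Its \emph{weight} is $\varphi(\rho(1))$. The chart is \emph{contractive} if $\varphi$ and $\rho$ are.
\end{definition}

We write $w=\rho(1)$ and $s=\varphi(1)$. The support homomorphisms of $\rho$ and $\varphi$ are $\pi$ and $\Pi$. Note that $\pi(c)x\in F$ when $x\in\overline{wF}$.

\begin{lemma}\label{bimod}
Let $f\ge0$ be continuous with $f(0)=0$. Then
\[
c\,f(\varphi)(x)=f(\varphi)(\pi(c)x)\qquad(c\in C,\ x\in\overline{wF}).
\]
If $x\in\her(w)$ commutes with $\rho(C)$, then $f(\varphi)(x)$ commutes with $C$.
\end{lemma}

\begin{proof}
Multiply $c\varphi(w)=\varphi(\pi(c)w)$ on the right by $s^j\Pi(y)$, with $y\in F$. This gives the formula for $f(t)=t^{j+1}$ and $x=wy$. The general case follows by linearity and density. The last assertion follows from the formula and its adjoint.
\end{proof}

\begin{lemma}\label{exist}
If $\dn A\le d$ and $C\subset B$ is separable and unital, there are $d+1$ contractive charts for $C$ whose weights add up to $1$.
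\end{lemma}

\begin{proof}
Choose representing sequences for a dense sequence of $C$. At the index $k$, apply Proposition \ref{perm}~d), with tolerance $1/k$, to the $k$-th entries of the first $k$ of them. The resulting maps induce the charts.
\end{proof}

The next lemma produces almost central elements. It is a version of a construction of L.~Robert and A.~Tikuisis \cite{rt}.

\begin{lemma}\label{aver}
Let $C$ be separable, unital and of finite nuclear dimension. Let $X\subset C$ be finite and $\eps>0$. There are finitely many positive contractions $b_\alpha\in C$, elements $t_{\alpha l}\in C$ and numbers $\lambda_{\alpha l}\ge0$ with the following property. For every $C^*$-algebra $E$ containing $C$ unitally, the maps
\[
R_\alpha(x)=\sum_l\lambda_{\alpha l}^{1/2}\,t_{\alpha l}xt_{\alpha l}^*,\qquad
S_\alpha(x)=\sum_l\lambda_{\alpha l}\,t_{\alpha l}xt_{\alpha l}^*
\]
are contractive on $E_\alpha=\overline{b_\alpha Eb_\alpha}$, and:
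\begin{enumerate}
\item $R_\alpha(x)^*R_\alpha(x)=S_\alpha(x^*x)$ for $x\in E_\alpha$;
\item $\|\sum_\alpha S_\alpha(b_\alpha)-1\|<\eps$;
\item $\|[c,\sum_\alpha R_\alpha(x_\alpha)]\|<\eps$ for $c\in X$ and all contractions $x_\alpha\in E_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=\dn C$ and $0<\eta<\eps/(2d+2)$. Take charts for $C$ in $C_\omega$ as in Lemma \ref{exist}, apply Lemma \ref{bimod} to $w^{1/2}$, and pass to a suitable index. For $0\le i\le d$ we obtain a contractive order zero map $\varphi_i:F_i\to C$ with $F_i$ finite-dimensional, a positive contraction $w_i\in F_i$, and elements $y_{ic}\in F_i$ for $c\in X$. They satisfy $\|\sum_i\varphi_i(w_i)-1\|<\eta$, and both $c\,f_\eta(\varphi_i)(w_i^{1/2})$ and $f_\eta(\varphi_i)(w_i^{1/2})\,c$ are within $\eta$ of $f_\eta(\varphi_i)(y_{ic})$.

Let $\alpha$ run over the simple summands of all the $F_i$. In the summand $\alpha$ of $F_i$, choose matrix units $e^\alpha_{ll'}$ diagonalising $w_i$, with eigenvalues $\lambda_{\alpha l}$. Put
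\[
b_\alpha=(\varphi_i(e^\alpha_{11})-\eta)_+,\qquad t_{\alpha l}=f_\eta(\varphi_i)(e^\alpha_{l1}).
\]
For $x\in E_\alpha$ we have $t_{\alpha l}^*t_{\alpha l'}x=\delta_{ll'}x$. This gives contractivity and a). The sum of the $S_\alpha(b_\alpha)$ over the summands of $F_i$ is $(\varphi_i-\eta)_+(w_i)$, which gives b).

For c), fix $i$ and sum over the summands of $F_i$ only. The element $x=\sum_{\alpha,l}t_{\alpha l}x_\alpha t_{\alpha l}^*$ is a contraction commuting with $f_\eta(\varphi_i)(F_i)$, and $\sum_\alpha R_\alpha(x_\alpha)=x\,f_\eta(\varphi_i)(w_i^{1/2})$. The commutator of this element with $c$ therefore has norm at most $2\eta$. Now sum over $i$.
\end{proof}

\section{General position}

We show that finitely many positive elements, each having infinitely many orthogonal copies, can be moved so as to become orthogonal to each other. Throughout this section $B=A_\omega$, where $A$ is unital and $d=\dn A<\infty$.

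\begin{lemma}\label{greedy}
Let $u_1,\dots,u_M$ be operators on a finite-dimensional Hilbert space with $\sum u_\mu u_\mu^*\le1$. Let $\beta\ge0$ and $L\ge1$ be integers, and let $V$ be a subspace of dimension at least $(L+1)\beta$. There is a projection $P$ of rank $\beta$, with range in $V$, such that $\|\sum_\mu u_\mu^*Pu_\mu\|\le M/L+1$.
\end{lemma}

\begin{proof}
We start from $P=0$ and increase the rank by one at a time. Suppose that $P$ has rank less than $\beta$ and that $Q=\sum u_\mu^*Pu_\mu$ satisfies the bound. The trace of $Q$ is less than $\beta$, so its spectral subspace $H_0$ for $(M/L,\infty)$ has dimension less than $L\beta/M$. Hence $V$ contains a unit vector $\xi$ orthogonal to the range of $P$ and to all the $u_\mu H_0$.

Adding $\xi$ to the range of $P$ adds to $Q$ a positive operator of trace at most $1$ which vanishes on $H_0$. The new operator is unchanged on $H_0$ and is at most $M/L+1$ on $H_0^\perp$.
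\end{proof}

\begin{proposition}\label{gp}
Let $\tau_1,\dots,\tau_r:\K\to B$ be contractive order zero maps, let $X\subset B$ be finite and let $\eps>0$. There are contractions $c_j\in\her(\tau_j(\K))$ such that
\[
\tau_j(e_{00})c_j=0,\qquad\|c_j^*c_j-\tau_j(e_{00})\|<\eps,\qquad\|c_{j'}^*xc_j\|<\eps
\]
for all $j'\ne j$ and $x\in X$.
\end{proposition}

\begin{proof}
We may assume that $X=X^*$ is nonempty and, after rescaling $X$ and decreasing $\eps$, that $r\sum_{x\in X}\|x\|^2\le1$. Fix $0<\eta<\eps/(d+2)$. Let $L$ be a large integer and $K=2(L+1)$. Put
\[
v_{j\nu}=f_\eta(\tau_j)(e_{\nu0})\qquad(1\le\nu\le(d+1)K).
\]
Let $(u_\mu)$ be the family of all the $xv_{j\nu}$. It has $M=r|X|(d+1)K$ members, and $\sum u_\mu u_\mu^*\le1$. The numbers
\[
T=4r|X|(d+1)+1\ge M/L+1,\qquad T'=r(d+1)^2T
\]
do not depend on $L$. We construct the $c_j$ one after another, subject also to
\begin{equation}\label{spread}
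\Big\|\sum_\mu u_\mu^*c_jc_j^*u_\mu\Big\|\le(d+1)^2T.
\end{equation}

Suppose that $c_1,\dots,c_{j-1}$ are known. Write $\tau=\tau_j$, $b=\tau(e_{00})$, $v_\nu=v_{j\nu}$ and
\[
y=\sum_{j'<j}\sum_{x\in X}x^*c_{j'}c_{j'}^*x.
\]
By \eqref{spread}, $\|\sum_\nu v_\nu^*yv_\nu\|<T'$. Apply Lemma \ref{exist} to a separable unital algebra $C$ containing all these data. Divide the indices $\nu$ into $d+1$ blocks of size $K$, one for each chart.

Consider one chart $(F,\varphi,\rho)$, with block $I$, and put $\tilde\rho=f_\eta(\rho)$. Lift the restriction of $\rho\tau$ to $M_{(d+1)K+1}$ to order zero maps into the $F_k$. Let $P_0$ be the spectral projection for $(\eta,1]$ of the lift of $\rho(b)$. Let $V_\nu$ be the partial isometry, given by the matrix units, from $P_0$ onto its $\nu$-th copy. We use the same letters for the classes in $F$.

The element $\rho(b)$ is the product of the commuting positive contractions $w$ and $\pi(b)$. Where this product is at least $\eta$, so is each factor. Therefore
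\[
f_\eta(w)P_0=P_0,\qquad V_\nu=\tilde\rho(v_\nu)P_0,\qquad
V_\nu^*\tilde\rho(y)V_\nu=P_0\tilde\rho(v_\nu^*yv_\nu)P_0 .
\]
In particular $\|\sum_{\nu\in I}V_\nu^*\tilde\rho(y)V_\nu\|<T'$. The same inequality holds, for $\omega$-almost all $k$, with a positive lift of $\tilde\rho(y)$. Lift also the row contraction $(\tilde\rho(u_\mu))_\mu$ to row contractions.

Now work in one simple summand of $F_k$, and let $\beta$ be the rank of $P_0$ there. The ranges of the $V_\nu$, $\nu\in I$, span a space of dimension $K\beta$. The compression of the lift of $\tilde\rho(y)$ to this space has trace at most $T'\beta$. It is thus at most $2T'/K$ on a subspace of dimension $K\beta/2=(L+1)\beta$. Lemma \ref{greedy} gives a projection $P$ of rank $\beta$ in this subspace, and $P$ is equivalent to $P_0$.

Doing this in every summand, we obtain a contraction $z\in F$ with
\[
z=\sum_{\nu\in I}V_\nu V_\nu^*z,\qquad z^*z=(\rho(b)-\eta)_+,
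\]
\[
\|z^*\tilde\rho(y)z\|\le2T'/K,\qquad
\Big\|\sum_\mu\tilde\rho(u_\mu)^*zz^*\tilde\rho(u_\mu)\Big\|\le T.
\]
Put $c_I=\varphi^{1/2}(z)$. Since $f_\eta(w)z=z$, Lemma \ref{bimod} gives $ac_I=\varphi^{1/2}(\tilde\rho(a)z)$ for $a\in C$. Hence
\[
\|c_I^*yc_I\|\le2T'/K,\qquad \Big\|\sum_\mu u_\mu^*c_Ic_I^*u_\mu\Big\|\le T.
\]
The same lemma gives $c_I=\sum_{\nu\in I}v_\nu\varphi^{1/2}(V_\nu^*z)$. So $bc_I=0$, and $c_I^*c_{I'}=0$ for distinct blocks. Moreover $c_I^*c_I=\varphi((\rho(b)-\eta)_+)$, so that $b-(d+1)\eta\le\sum_Ic_I^*c_I\le b$.

Set $c_j=(\sum_Ic_I)f_\eta(b)$. This is a contraction in $\her(\tau(\K))$ which satisfies the first two assertions and \eqref{spread}. For $j'<j$ and $x\in X$,
\[
\|c_{j'}^*xc_j\|^2\le\|c_j^*yc_j\|\le2(d+1)^2T'/K,
\]
which is less than $\eps^2$ if $L$ was chosen large enough. Taking adjoints covers $j'>j$.
\end{proof}

\begin{proposition}\label{move}
For $1\le j\le r$, let $C_j\subset B$ be a separable unital subalgebra of finite nuclear dimension, and let $\tau_j:\K\to B\cap C_j'$ be a contractive order zero map. There are unitaries $U_j\in B\cap C_j'$ such that the elements $U_j\tau_j(e_{00})U_j^*$ are pairwise orthogonal.
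\end{proposition}

\begin{proof}
Fix finite sets $X_j\subset C_j$ and $\eps>0$. Apply Lemma \ref{aver} to each $C_j$, with disjoint sets $\Lambda_j$ of indices $\alpha$. For $\alpha\in\Lambda_j$, the map $b_\alpha\tau_j$ has order zero. Apply Proposition \ref{gp} to all these maps, to the set of all $t_{\alpha l}^*t_{\alpha'l'}$, and to a tolerance $\eps'$.

We get contractions $c_\alpha\in\her(b_\alpha)$. The element $\tau_j(e_{00})c_\alpha$ lies in $\overline{b_\alpha B}$ and is annihilated by $b_\alpha$, so it is zero. Put $c_j=\sum_{\alpha\in\Lambda_j}R_\alpha(c_\alpha)$. Then $\tau_j(e_{00})c_j=0$, and $c_j$ commutes with $X_j$ up to $\eps$. As $\eps'\to0$, the products $R_\alpha(c_\alpha)^*R_{\alpha'}(c_{\alpha'})$ tend to $0$ for $\alpha\ne\alpha'$, and to $S_\alpha(b_\alpha)\tau_j(e_{00})$ for $\alpha=\alpha'\in\Lambda_j$.

By Lemma \ref{aver}~b) and the $\eps$-test, there are therefore $c_j\in B\cap C_j'$ with
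\[
c_j^*c_j=\tau_j(e_{00}),\qquad c_j^2=0,\qquad c_{j'}^*c_j=0\quad(j'\ne j).
\]
The elements $c_jc_j^*$ are pairwise orthogonal. A contraction of square zero generates a quotient of the cone over $M_2$. A rotation in this cone shows that $c_j^*c_j$ and $c_jc_j^*$ are approximately unitarily equivalent in $C^*(1,c_j)$. A last use of the $\eps$-test gives $U_j$.
\end{proof}

\section{Flat covers}

We identify $\cO_2$ with the corner $\cO_2\otimes e_{00}$ of $\cO_2\otimes\K$.

\subsection{Cutting at one spectral value}

We begin with a rotation argument of the type introduced by I.~D.~Berg \cite{be}.

\begin{lemma}\label{sort}
Let $0=d_0<d_1<\dots<d_K<d_{K+1}=1$, with all gaps at most $\eps$. There is a continuous path of unitaries $U(t)\in M_{K+1}$, $t\in[0,1]$, such that
\[
\|U(t)\diag(t,d_1,\dots,d_K)U(t)^*-\diag(d_0,\dots,d_K)\|\le\eps .
\]
\end{lemma}

\begin{proof}
Start from $U(0)=1$. As $t$ runs through $[d_\nu,d_{\nu+1}]$, with $\nu<K$, multiply $U(d_\nu)$ on the left by the rotation of the coordinates $\nu,\nu+1$ through an angle increasing from $0$ to $\pi/2$. The conjugated matrix then has the entry $d_{l+1}$ in each position $l<\nu$ and the entry $d_l$ in each position $l>\nu+1$. In between it has a $2\times2$ block with spectrum in $[d_\nu,d_{\nu+1}]$. Keep $U$ constant on $[d_K,1]$.
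\end{proof}

\begin{proposition}\label{cut}
Let $F$ be matricial and let $C\subset F$ be a separable unital subalgebra of finite nuclear dimension. Let $w$ be a self-adjoint element of the centre of $C$, and let $\lambda$ be real. There are a positive contraction $\chi\in F\cap C'$ and a contractive order zero map $\sigma:\cO_2\otimes\K\to F\cap C'$ such that
\[
w\sigma(\cdot)=\lambda\sigma(\cdot),\qquad\chi(w-\lambda)=(w-\lambda)_+,
\]
\[
[\sigma(\kappa),\chi]=0,\qquad(1-\sigma(\kappa))\chi(1-\chi)=0 .
\]
\end{proposition}

\begin{proof}
\emph{I) A slice with many copies.} Fix $K\ge1$. We claim that $F\cap C'$ contains positive contractions $\chi,z,p_+,p_-$ and elements $v_1^\pm,\dots,v_K^\pm$ with
\begin{equation}\label{slice}
\begin{gathered}
\chi(w-\lambda)=(w-\lambda)_+,\qquad(w-\lambda)z=0,\qquad(1-z)\chi(1-\chi)=0,\\
p_++p_-=z,\qquad[z,p_+]=[z,\chi]=0,\qquad(v_\nu^\pm)^*v_\mu^\pm=\delta_{\nu\mu}p_\pm,\\
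zv_\nu^\pm=0,\qquad\chi v_\nu^+=v_\nu^+,\qquad\chi v_\nu^-=0 .
\end{gathered}
\end{equation}
By the $\eps$-test, approximate solutions suffice. Apply Lemma \ref{aver} to a finite subset of $C$ and to $\eps>0$, and let $r$ be the number of indices $\alpha$. Choose $2Kr+1$ disjoint closed intervals in $(\lambda-\eps,\lambda+\eps)$, numbered from left to right. Let $z_i$ be a continuous function of $w$ with values in $[0,1]$, supported in the $i$-th interval and equal to $1$ on a smaller interval.

Lift the $b_\alpha z_i$ to positive contractions, and fix $0<\eta<\eps/r$. In a simple summand of $F_k$, let $n_\alpha(i)$ be the number of eigenvalues larger than $\eta$ of the lift of $b_\alpha z_i$. For each $\alpha$ in turn, reserve the $2K$ indices with the largest values of $n_\alpha$ among those not yet reserved. One index $i_0$ remains. It satisfies $n_\alpha(i_0)\le n_\alpha(i)$ whenever $i$ is reserved for $\alpha$.

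Among the indices reserved for $\alpha$, choose $K$ which lie on the same side of $i_0$, say $i(\alpha,1),\dots,i(\alpha,K)$. Put $\alpha$ in $\Lambda_+$ if they lie to the right, and in $\Lambda_-$ otherwise. These choices have finitely many possible outcomes. Grouping the simple summands accordingly splits $F$ into finitely many direct summands, which we treat separately. We may thus assume that the outcome is constant.

The rank inequalities give $x_{\alpha\nu}\in F$ with
\[
x_{\alpha\nu}^*x_{\alpha\nu}=(b_\alpha z_{i_0}-\eta)_+,\qquad
f_\eta(b_\alpha z_{i(\alpha,\nu)})x_{\alpha\nu}=x_{\alpha\nu}.
\]
These are contractions in $\her(b_\alpha)$. Put
\[
z=z_{i_0},\qquad v_\nu^\pm=\sum_{\alpha\in\Lambda_\pm}R_\alpha(x_{\alpha\nu}),\qquad
p_\pm=z\sum_{\alpha\in\Lambda_\pm}S_\alpha(b_\alpha).
\]
Let $\chi$ be a continuous increasing function of $w$ which passes from $0$ to $1$ inside the interval where $z=1$. Since $w$ is central in $C$, the element $R_\alpha(x_{\alpha\nu})$ lies in $\overline{z_{i(\alpha,\nu)}F}$. These elements therefore have pairwise orthogonal ranges. By Lemma \ref{aver}, the relations \eqref{slice} and the required commutation relations hold up to errors tending to $0$ with $\eps$. This proves the claim.

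\medskip
\emph{II) The cone over $\cO_2\otimes\K$.} By Theorem \ref{qd}, there are completely positive contractions $\varsigma:\cO_2\otimes\K\to M_K$ which are asymptotically of order zero, and for which the spectrum of $\varsigma(\kappa)$ becomes dense in $[0,1]$. Given $\eps>0$, take such a map far out in the sequence. In a suitable basis, $\varsigma(\kappa)$ is within $\eps$ of $\Delta=\diag(d_1,\dots,d_K)$, with the $d_\nu$ as in Lemma \ref{sort}. Regard $M_K$ as the corner of $M_{K+1}$ complementary to $e_{00}$.

Take a solution of \eqref{slice} for this $K$. The algebra $Z=C^*(p_+,p_-)$ is commutative. Let $Z_\pm$ be its ideal generated by $p_\pm$. The polar decompositions of the $v_\nu^\pm$ define homomorphisms
\[
\iota_\pm:Z_\pm\otimes M_{K+1}\to F\cap C',\qquad
\iota_\pm(x\otimes e_{00})=x,\qquad\iota_\pm(p_\pm^{1/2}\otimes e_{\nu0})=v_\nu^\pm .
\]
Their ranges are annihilated by $w-\lambda$. The three algebras $Z$, $\iota_+(Z_+\otimes M_K)$ and $\iota_-(Z_-\otimes M_K)$ are pairwise orthogonal. Put
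\[
b_\pm=f_{1/8}(p_\pm),\qquad a=(2z-1)_+,\qquad
e_0=\iota_+(b_+\otimes\Delta)+\iota_-(b_-\otimes\Delta).
\]
By \eqref{slice}, the element $a+e_0$ commutes with $\chi$ and acts as a unit on $\chi(1-\chi)$.

We now conjugate $a+e_0$ close to $e_0$. Let $a'=af_{1/4}(p_-)$. On the spectrum of $Z$, we have $b_+=1$ wherever $a\ne a'$, and $b_-=1$ wherever $a'\ne0$. With $U$ from Lemma \ref{sort}, the element $U(a')^*U(a)-1$ vanishes where $a=a'$, so it belongs to $Z_+\otimes M_{K+1}$. The unitary $1+\iota_+(U(a')^*U(a)-1)$ conjugates $a+e_0$ to within $2\eps$ of $a'+e_0$. In the same way, $1+\iota_-(U(0)^*U(a')-1)$ conjugates $a'+e_0$ to within $2\eps$ of $e_0$.

Let $W\in F\cap C'$ be the product of these two unitaries, so that $\|W(a+e_0)W^*-e_0\|\le4\eps$. The completely positive contraction
\[
\sigma(x)=W^*\big(\iota_+(b_+\otimes\varsigma(x))+\iota_-(b_-\otimes\varsigma(x))\big)W
\]
takes values in $F\cap C'$ and is annihilated by $w-\lambda$. It is asymptotically of order zero, and $\|\sigma(\kappa)-(a+e_0)\|\le5\eps$. We conclude by the $\eps$-test, taking as unknowns $\chi$ and the values of a homomorphism on a countable dense subring of the cone over $\cO_2\otimes\K$.
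\end{proof}

\subsection{Cutting all the colours}

\begin{proposition}\label{flat}
Let $D$ be separable and unital with $\dn D\le n$, and let $L\ge1$. There are contractive charts $(F_j,\varphi_j,\rho_j)$, $0\le j\le n$, for $D\subset D_\omega$, whose weights add up to $1$, together with the following data. For each $j$ there are a contractive order zero map $\sigma_j:\cO_2\to F_j\cap\rho_j(D)'$ and pairwise orthogonal positive elements $\gamma_{j0},\dots,\gamma_{jL}$ of $F_j\cap\rho_j(D)'$. With $w_j=\rho_j(1)$, they satisfy:
\begin{enumerate}
\item $\sigma_j(\kappa)+\sum_{l=0}^L\gamma_{jl}=1$;
\item $\|(w_j-l/L)\gamma_{jl}\|\le1/L$;
\item $f_{1/L}(w_j)$ acts as a unit on $\sigma_j(\cO_2)$, and on $\gamma_{jl}$ for $l\ge1$;
\item the elements $\varphi_j(\sigma_j(1))$, $0\le j\le n$, are pairwise orthogonal.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the charts of Lemma \ref{exist}. Fix $j$ and omit it from the notation. The algebra $C^*(1,\rho(D))$ is a quotient of the unitised cone over $D$, so it has finite nuclear dimension. The element $w$ is central in it. Apply Proposition \ref{cut} at $\lambda=l/L$, for $1\le l\le L$, to obtain $\chi_l$ and $\sigma^{(l)}$.

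As $w$ takes different scalar values on the ranges of the $\sigma^{(l)}$, these ranges are orthogonal. So $\sigma=\sum_l\sigma^{(l)}$ is a contractive order zero map on $\cO_2\otimes\K$. Put $\chi_0=1$ and $\chi_{L+1}=0$. The element $\chi_l$ is $0$ where $w<l/L$ and $1$ where $w>l/L$. Hence $\chi_l\chi_{l+1}=\chi_{l+1}$, all the $\chi_l$ commute with $\sigma(\kappa)$, and $(1-\sigma(\kappa))\chi_l(1-\chi_l)=0$. It follows that the elements
\[
\gamma_l=(1-\sigma(\kappa))(\chi_l-\chi_{l+1})
\]
are positive and pairwise orthogonal. They satisfy a), and $\gamma_l$ is supported where $l/L\le w\le(l+1)/L$. This gives b) and c).

Now restore the index $j$, and put $C_j=C^*(D,\varphi_j(w_j))$. This is a quotient of $C[0,1]\otimes D$. By c) and Lemma \ref{bimod}, the order zero map $x\mapsto\varphi_j(\sigma_j(1\otimes x))$ on $\K$ commutes with $C_j$. Let $U_j$ be the unitaries of Proposition \ref{move}. Replacing $\varphi_j$ by $U_j\varphi_j(\cdot)U_j^*$ does not change $\varphi_j\rho_j$. After restricting $\sigma_j$ to $\cO_2$, we obtain d).
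\end{proof}

\section{Extensions}

Let $A$ be separable and unital. An \emph{ambient algebra} for $A$ is an algebra $B=M_m(A)_\omega$, for some $m$ and some ultrafilter, in which $A$ is embedded diagonally. We write $\pp\in B\cap A'$ for the first diagonal matrix unit.

\subsection{Monochromatic and diffuse elements}

\begin{definition}
A positive element of $B\cap A'$ is \emph{monochromatic} if it is the weight of a chart for $A$. A positive element $y$ is \emph{diffuse} if it lies in a separable $\cO_2$-stable subalgebra $\cE\subset B\cap A'$ such that
\[
\Sp(\pi(y))=[0,\|\pi(y)\|]
\]
for every irreducible representation $\pi$ of $\cE$.
\end{definition}

The same equality then holds in every representation of $\cE$, since in any quotient the norm of $y$ is attained in an irreducible representation. We allow $y=0$ and $\cE=0$. Monochromatic elements are stable under block diagonal sums and under conjugation by unitaries commuting with $A$.

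\begin{lemma}\label{orth}
Let $g,h\in B$ be monochromatic with $\|gh\|\le\eta$, where $\eta>0$. Then $(g+h)\oplus0$ is within $8\sqrt\eta$ of a monochromatic element of $M_2(B)$.
\end{lemma}

\begin{proof}
Put $x=f_{\sqrt\eta}(h)$ and $x'=(1-x^2)^{1/2}$. The four elements $xg$, $(1-x')g$, $x'h$ and $(1-x)h$ have norm at most $\sqrt\eta$. Conjugate $g\oplus h$ by the unitary $\left(\begin{smallmatrix}x'&x\\-x&x'\end{smallmatrix}\right)$.
\end{proof}

\begin{lemma}\label{onecol}
Suppose that $d=\dn A<\infty$. If $y\in B$ is diffuse, then $y\oplus0$ is a norm limit of monochromatic elements of $M_{2d+2}(B)$.
\end{lemma}

\begin{proof}
Lemma \ref{exist} gives contractive charts $(F_i,\varphi_i,\rho_i)$ for $C^*(A,\cE)$, with weights $h_0,\dots,h_d$ of sum $1$. Put $\eta=1/(d+2)$. By Lemma \ref{bimod}, $(F_i,f_\eta(\varphi_i),f_\eta(\rho_i))$ is also a chart for $C^*(A,\cE)$. Its weight $p_i$ is a positive contraction acting as a unit on $(h_i-\eta)_+$. The maps $a\mapsto f_\eta(\rho_i)(ya)$ show that $\diag(yp_0,\dots,yp_d)$ is monochromatic.

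Let $P$ be the unital algebra generated by the $h_i$ and the $p_i$. It commutes with $A$ and $\cE$. An irreducible representation of $\cE\otimes_{\max}P$ is given by commuting factor representations $\pi_1,\pi_2$. A nonzero element of a factor and a nonzero element of its commutant have nonzero product. So the joint spectrum of $\pi_1(y)$ and $\pi_2(p_i)$ is the product of their spectra, and
\[
\Sp(\pi_1(y)\pi_2(p_i))=\big[0,\|\pi_1(y)\|\,\|\pi_2(p_i)\|\big].
\]
For some $i$ we have $\|\pi_2(h_i)\|>\eta$, and then $\|\pi_2(p_i)\|=1$.

Hence $\diag(y\otimes p_0,\dots,y\otimes p_d)$ and $(y\otimes1)\oplus0$ have the same spectrum in every irreducible representation of $M_{d+1}(\cE\otimes_{\max}P)$. This algebra is separable and $\cO_2$-stable. Apply Theorem \ref{gabe}, and map the unitaries into $M_{2d+2}(B\cap A')$.
\end{proof}

The next lemma is the reason why the extra colour can be used repeatedly.

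\begin{lemma}\label{add}
Let $y_1\in\cE_1$ be diffuse. Let $\hat\sigma_j:\cO_2\to B\cap A'\cap\cE_1'$ be finitely many contractive order zero maps with pairwise orthogonal ranges. Let $m_j\in B\cap A'$ be positive and commute with $\hat\sigma_j(\cO_2)$. Then $y=y_1+\sum_j\hat\sigma_j(\kappa)m_j$ is diffuse.
\end{lemma}

\begin{proof}
The algebra $Q_j=C^*(1,m_j,\cE_1)$ commutes with $\hat\sigma_j(\cO_2)$. Let $\cI_j$ be the image of the resulting homomorphism on $C_0(0,1]\otimes\cO_2\otimes Q_j$. The $\cI_j$ are pairwise orthogonal ideals of the $C^*$-algebra $\cE=\cE_1+\sum_j\cI_j$. This algebra contains $y$, and is $\cO_2$-stable by Theorem \ref{ssa}.

Let $\pi$ be an irreducible representation of $\cE$. If it vanishes on all the $\cI_j$, then $\pi(y)=\pi(y_1)$ has the required spectrum. Otherwise it is nondegenerate on one $\cI_j$ and vanishes on the others. Extending it to multipliers gives commuting unital representations of $\cO_2$ and of $C[0,1]\otimes Q_j$, the second of which agrees with $\pi$ on $\cE_1$. Let $Q$ be the image of the second. Since $\cO_2$ is simple and nuclear, the two images generate $\cO_2\otimes Q$.

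In this algebra $\pi(y)=\kappa\otimes a+1\otimes b$, where $a\ge0$ and $b=\pi(y_1)$. Its spectrum is $\bigcup_{0\le t\le1}\Sp(ta+b)$. This set contains $\Sp(b)=[0,\|b\|]$ and all the numbers $\|ta+b\|$. It is therefore $[0,\|a+b\|]$.
\end{proof}

\begin{definition}
A separable unital algebra $A$ has \emph{property $(P_n)$} if for every $\delta>0$ some ambient algebra contains monochromatic elements $h_0,\dots,h_n$ and a diffuse element $y$ with
\[
\|h_0+\dots+h_n+y-\pp\|<\delta .
\]
\end{definition}

\begin{proposition}\label{Pn}
If $A$ has property $(P_n)$ and finite nuclear dimension, then $\dn A\le n+1$.
\end{proposition}

\begin{proof}
By Lemma \ref{onecol}, a larger ambient algebra contains $n+2$ monochromatic elements whose sum is within $2\delta$ of $\pp$. Their charts satisfy $\|\sum_j\varphi_j\rho_j(a)-a\pp\|\le2\delta\|a\|$. As $A$ is separable and nuclear, the $\rho_j$ have completely positive lifts \cite{ce}. Thus the corner embedding $A\to M_m(A)$ is approximated within $3\delta$, on any finite set of contractions containing $1$, by a sum of $n+2$ maps $\varphi_j\rho_j$. Here $\rho_j$ is completely positive with finite-dimensional target, and $\varphi_j$ has order zero.

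On a simple summand, $\|\varphi_j(x)\|$ is proportional to $\|x\|$. Discard the summands where $\varphi_j=0$, and rescale $\varphi_j$ and $\rho_j$ inversely on the others so that $\varphi_j$ is isometric. Then $\|\rho_j\|=\|\varphi_j\rho_j(1)\|\le1+3\delta$. Dividing by $1+3\delta$ makes $\rho_j$ contractive.

Finally, compress $A\otimes\K$ to $A\otimes M_l$ and apply these approximations tensored with the identity of $M_l$. Then embed $M_m\otimes M_l$ in $\K$ so that its first corner $M_l$ returns to its original place. This shows that $\dn(A\otimes\K)\le n+1$, and Proposition \ref{perm}~a) concludes.
\end{proof}

\subsection{Adding a quotient}

\begin{proposition}\label{step}
Let $J$ be a proper closed ideal of a separable unital algebra $A$. If $J^+=J+\C1$ has property $(P_n)$ and $\dn A/J\le n$, then $A$ has property $(P_n)$.
\end{proposition}

\begin{proof}
Put $D=A/J$. Fix $\delta>0$, an integer $L>1/\delta$, and an ultrafilter $\omega$ on $\N$.

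\medskip
\emph{I) The two systems of charts.} By hypothesis, some algebra $B_0=M_m(J^+)_{\omega'}$ carries charts $(G_j^0,\psi_j^0,\theta_j^0)$ for $J^+$, with weights $h_j^0$, and a diffuse element $y^0\in\cE^0$, such that $\|\sum_jh_j^0+y^0-\pp\|<\delta$.

The algebra $B_1=(M_m(A)_{\omega'})_\omega$ is ambient for $A$. It contains $A_\omega$, and it contains $B_0$ as constant sequences. The $h_j^0$ and $\cE^0$ commute with $J_\omega$. A quasicentral approximate unit of $J$ defines a positive contraction $u\in J_\omega\cap A'$ acting as a unit on $J$. Put $C_1=C^*(A,u)$, so that $uC_1\subset J_\omega$. Set
\[
G_j=(G_j^0)_\omega,\qquad\psi_j=(\psi_j^0)_\omega,\qquad\theta_j(c)=(\theta_j^0)_\omega(uc)\quad(c\in C_1).
\]
Then $(G_j,\psi_j,\theta_j)$ is a chart for $C_1$, with weight $h_j=uh_j^0$. The algebra $\cE_1=C^*(u\cE^0)$ commutes with $C_1$ and is a quotient of $C_0(0,1]\otimes\cE^0$. Hence $y_1=uy^0$ is diffuse.

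Now put $B=(B_1)_\omega$ and $C=(C_1)_\omega$. We keep the letters $\psi_j,\theta_j$ for the ultrapowers of these maps. They form a chart for $C$ with the same weight $h_j$. Both $\cE_1$ and $\pp$ commute with $C$.

Apply Proposition \ref{flat} to $D$ and $L$. The formula $a+J\mapsto(1-u)a$ defines a contractive order zero map $D\to C_1$. Compose $\varphi_j$ with its ultrapower, compose $\rho_j$ with the quotient map $A\to D$, and keep the same letters. Then $\varphi_j:F_j\to C$ is induced by order zero maps $\varphi_{j,k}:F_{j,k}\to C_1$. By Remark \ref{iter}, $(F_j,\varphi_j,\rho_j)$ is a chart for $A$ in $B$. Properties a)--d) of Proposition \ref{flat} still hold. The weights $g_j$ of these charts add up to $1-u$, so
\begin{equation}\label{total}
\Big\|\sum_{j=0}^n(\pp g_j+h_j)+y_1-\pp\Big\|<\delta .
\end{equation}

In II) and III) we fix $j$ and omit it. As before, $w,s,\pi,\Pi$ refer to the chart $(F,\varphi,\rho)$. We write $w'=\theta(1)$, and $\pi'$ for the support homomorphism of $\theta$.

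\medskip
\emph{II) Cutting the chart of the ideal.} Choose $0<\eta\le\delta$ with $64\eta\|\psi\|<\delta^2$. Choose $0<\eta'\le\eta$ with $\eta'\|w'\|\le\eta/2$, and put $f=f_{\eta'}$.

Fix $k$ and put $s_k=\varphi_k(1)$. The order zero map $\zeta=\theta\varphi_k:F_k\to G$ commutes with $w'$. Consider a simple summand of $F_k$, with matrix units $e_{ll'}$. By Theorem \ref{lin}, the commuting elements $\zeta(e_{11})$ and $w'$ of the matricial algebra $G$ have commuting self-adjoint lifts. The spectral projections for $[\eta,\infty)$ of the first lifts define a projection $q'\in G$. It commutes with $\zeta(e_{11})$ and $w'$, and
\[
f_\eta(\zeta(e_{11}))q'=q',\qquad\|\zeta(e_{11})(1-q')\|\le\eta.
\]
Let $q_k$ be the sum of the elements $f_\eta(\zeta)(e_{l1})\,q'f_\eta(\zeta)(e_{1l})$, over all $l$ and all summands. It is a projection commuting with $w'$ and $\zeta(F_k)$, and
\[
f_\eta(\theta(s_k))q_k=q_k,\qquad\|\theta(s_k)(1-q_k)\|\le\eta .
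\]
Since $\theta(s_k)=w'\pi'(s_k)$, the choice of $\eta'$ gives $\theta(1-f(s_k))f_\eta(\theta(s_k))=0$. Hence $\theta(1-f(s_k))q_k=0$.

Put $\mu_k=\psi(w'q_k)\ge0$. By Lemma \ref{bimod}, $c\mu_k=\psi(\theta(c)q_k)$ for $c\in C_1$. So $\mu_k$ commutes with $\varphi_k(F_k)$, and $f(s_k)\mu_k=\mu_k$. Let $q\in G_\omega$ and $\mu=\psi(w'q)\in B$ be the classes of $(q_k)$ and $(\mu_k)$. As $h-\mu=\psi(w'(1-q))$, we have
\begin{equation}\label{mu}
[\mu,\varphi(F)]=0,\qquad f(s)\mu=\mu,\qquad\mu(h-\mu)=0,\qquad\|s(h-\mu)\|\le\eta\|\psi\| .
\end{equation}
Write $\tilde\varphi=f(\varphi)$. Then $\mu\tilde\varphi(x)=\mu\Pi(x)$ for all $x\in F$.

\medskip
\emph{III) Redistributing the weight.} Put $e=\sigma(\kappa)$ and $\gamma=\sum_{l\ge1}\gamma_l$. Then $\gamma_0+\gamma+e=1$ and $\gamma_0\gamma=0$. We split $\pp g+h$, up to a small error, into three parts.

For the first part, lift $\gamma_1,\dots,\gamma_L$ to pairwise orthogonal positive elements. Their supports define orthogonal projections $P_l\in F$ with $P_l\gamma_l=\gamma_l$. The algebra $F^\flat=\bigoplus_{l\ge1}P_lFP_l$ is matricial, and $v=\sum_l(l/L)P_l$ is central in it. For $x\in F^\flat$, put
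\[
\Phi(x)=\pp\varphi(vx)+\mu\tilde\varphi(x)=\big(\pp s\Pi(v)+\mu\big)\Pi(x).
\]
The first factor on the right is positive and commutes with $\Pi(F^\flat)$, so $\Phi$ has order zero. The same argument applies at each index $k$, so $\Phi$ is internal by Remark \ref{iter}. The map $a\mapsto\pi(a)\gamma$ has order zero and takes values in $F^\flat$. By Lemma \ref{bimod}, $\Phi(\pi(a)\gamma)=a\Phi(\gamma)$. Hence
\[
g^\flat=\Phi(\gamma)=\pp\varphi(v\gamma)+\mu\Pi(\gamma)
\]
is monochromatic.

For the second part, put $\Gamma=\tilde\varphi(\gamma+e)$. By Lemma \ref{bimod}, this positive contraction commutes with $A$, and $A\Gamma\subset\tilde\varphi(F)$. The projection $q$ commutes with $w'$ and with $\pi'(C^*(\varphi(F)))$. So $q\pi'(\Gamma)$ is a positive contraction commuting with $\theta(A)$. Therefore
\[
\theta^\flat(a)=\theta(a)-\theta(a\Gamma)q=(1-q\pi'(\Gamma))\theta(a)
\]
defines an order zero map $A\to G_\omega$, and $\psi(\theta^\flat(a))=a(h-\Gamma\mu)$. Hence
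\[
h^\flat=h-\mu\Pi(\gamma+e)=(h-\mu)+\mu\Pi(\gamma_0)
\]
is monochromatic. From $\gamma\gamma_0=0$ and \eqref{mu} we get $g^\flat h^\flat=\pp\Pi(v\gamma)s(h-\mu)$, so
\begin{equation}\label{almost}
\|g^\flat h^\flat\|\le\eta\|\psi\|<\delta^2/64 .
\end{equation}

For the third part, put
\[
\hat\sigma=\tilde\varphi\circ\sigma,\qquad m=\pp g+\mu\,\tilde\varphi(f_{1/L}(w)).
\]
By Lemma \ref{bimod}, the range of $\hat\sigma$ commutes with $A$. It lies in $C$, so it commutes with $\cE_1$. For $a\in A$, the same lemma shows that $a\,\tilde\varphi(f_{1/L}(w))=\tilde\varphi(f_{1/L}(w))\,a$ lies in $\tilde\varphi(F)$, and hence commutes with $\mu$. So the positive element $m$ commutes with $A$. It also commutes with $\hat\sigma(\cO_2)$, because $w$ commutes with $\sigma(\cO_2)$. By property c),
\[
\hat\sigma(\kappa)m=\pp f(s)\varphi(we)+\mu\Pi(e).
\]

The sum of the three parts is $\pp\big(\varphi(v\gamma)+f(s)\varphi(we)\big)+h$. Now
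\[
w-we-v\gamma=\sum_{l=0}^L(w-l/L)\gamma_l
\]
is an orthogonal sum, of norm at most $1/L$ by b). Also $\|(1-f(s))s\|\le\eta$. Thus
\begin{equation}\label{three}
\|g^\flat+h^\flat+\hat\sigma(\kappa)m-(\pp g+h)\|\le2\delta .
\end{equation}

\medskip
\emph{IV) Conclusion.} Restore the index $j$. We have $\hat\sigma_j(1)\in\her(\varphi_j(\sigma_j(1)))$, so by d) the maps $\hat\sigma_j$ have pairwise orthogonal ranges. By Lemma \ref{add}, the element $y=y_1+\sum_j\hat\sigma_j(\kappa)m_j$ is diffuse. By \eqref{almost} and Lemma \ref{orth}, each $(g_j^\flat+h_j^\flat)\oplus0$ is within $\delta$ of a monochromatic element $r_j\in M_2(B)$. Then \eqref{total} and \eqref{three} give
\[
\|r_0+\dots+r_n+(y\oplus0)-(\pp\oplus0)\|\le(3n+4)\delta .
\]
As $\delta$ was arbitrary, $A$ has property $(P_n)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $n=\max_l\dn(J_l/J_{l-1})$, which we may assume finite.

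Suppose first that $A$ is separable. The algebra $J_0^+=\C$ has property $(P_n)$. The quotient $J_l^+/J_{l-1}=(J_l/J_{l-1})^+$ has nuclear dimension at most $n$. By Proposition \ref{step} and induction, $A^+$ has property $(P_n)$. Its nuclear dimension is finite by Proposition \ref{perm}~b). Proposition \ref{Pn} gives $\dn A\le n+1$.

In general, let $X\subset A$ be finite. Using Proposition \ref{perm}~c), choose separable subalgebras $X\subset E_1\subset E_2\subset\cdots$ of $A$ with the following property. For all $k$ and $l$, some subalgebra of $J_l/J_{l-1}$ of nuclear dimension at most $n$ lies between the images of $E_k\cap J_l$ and $E_{k+1}\cap J_l$. Let $E$ be the closure of $\bigcup_kE_k$. Its ideal $E\cap J_l$ is the closure of $\bigcup_k(E_k\cap J_l)$. Hence $(E\cap J_l)/(E\cap J_{l-1})$ has nuclear dimension at most $n$, and $\dn E\le n+1$. The downward maps of an approximation of $E$ extend to $A$ by Arveson's theorem. As $X$ was arbitrary, $\dn A\le n+1$.
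\end{proof}

\section{Nuclear dimension of graded $C^*$-algebras}

Let $(\gA,(A_i)_{i\in\cL})$ be graded. For a subset $\cF\subset\cL$, write $\gA_\cF=\sum_{i\in\cF}A_i$. We need the following facts.

\begin{proposition}[{\cite[Propositions 2.2.3, 2.2.4 and 2.4.1]{mag}}]\label{graded}\
\begin{enumerate}
\item If $\cF$ is a finite subsemilattice, then $\gA_\cF$ is a $C^*$-algebra. The algebra $\gA$ is the inductive limit of these subalgebras.
\item Let $\cL_i=\{j\in\cL:j\ge i\}$. The closure of $\gA_{\cL_i}$ is a quotient of $\gA$, and it contains $A_i$ as an ideal.\qed
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem A]
The first inequality follows from Proposition \ref{graded}~b) and Proposition \ref{perm}~a).

For the second, let $\cF$ be a finite subsemilattice. Number its elements $i_1,\dots,i_N$ so that $i_k\le i_l$ implies $k\le l$. Each set $\{i_1,\dots,i_l\}$ is downward closed in $\cF$. So $J_l=A_{i_1}+\dots+A_{i_l}$ is an ideal of $\gA_\cF$, and it is closed by Proposition \ref{graded}~a). By linear independence, $J_l/J_{l-1}\cong A_{i_l}$. Theorem B gives $\dn\gA_\cF\le1+\sup_i\dn A_i$. This bound does not depend on $\cF$, so it passes to the inductive limit.
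\end{proof}

\begin{remark}
The diffuse element in property $(P_n)$ is the only source of the extra unit in Theorems A and B. We have not found a way to distribute it among the other $n+1$ colours, and we know no example in which the upper bound is strictly larger than the lower one and is attained.
\end{remark}

\section{Examples}

\begin{example}[Semilattices of subgroups]
Let $G$ be a second countable locally compact group. Let $\cL$ be a family of closed subgroups which is stable under finite intersections. Assume that for $H,K\in\cL$ the set $HK$ is closed and the product map $H\times K\to HK$ is open. By \cite[Propositions 6.1.2 and 4.2.1]{mag}, there is a graded algebra $\gA$ with components $C_0(G/H)$, and $\gA\rtimes G$ is graded by the $C_0(G/H)\rtimes G$. These are stably isomorphic to $C^*(H)$ \cite{gr}. Theorem A gives
\[
\sup_{H\in\cL}\dn C^*(H)\le\dn(\gA\rtimes G)\le1+\sup_{H\in\cL}\dn C^*(H).
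\]
The $N$-body algebras are the case of subspaces of a finite-dimensional vector space.
\end{example}

\begin{example}[An infinite chain]
Let $A$ be separable and let $X$ be a countably generated $C^*$-correspondence over $A$. No condition is imposed on the left action. On the Fock module $\bigoplus_{k\ge0}X^{\otimes k}$, let $A_0$ be the image of $A$. For $k\ge1$, let $A_k$ be the copy of $\K(X^{\otimes k})$ which acts on the first $k$ tensor factors, and by zero in degrees less than $k$. The closure $\gA$ of $\sum_kA_k$ is the core of the Toeplitz--Pimsner algebra of $X$.

We have $A_kA_l\subset A_{\max(k,l)}$. Looking at the lowest degree shows that the $A_k$ are linearly independent. So $\gA$ is graded by $\N$ with the reversed order. By Kasparov's stabilisation theorem, each $A_k$ is isomorphic to a hereditary subalgebra of $A\otimes\K$. Therefore
\[
\dn A\le\dn\gA\le\dn A+1 .
\]
The upper bound passes to the core of the Cuntz--Pimsner algebra, which is a quotient of $\gA$.
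\end{example}

\end{document}
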